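\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cB}{\mathcal B}
\newcommand{\cN}{\mathcal N}
\newcommand{\cD}{\mathcal D}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\Vis}{\operatorname{Vis}}
\newcommand{\Exc}{\operatorname{Exc}}
\newcommand{\Tan}{\operatorname{Tan}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[Exceptional sets at the critical dimension]{Countably many exceptions in the projection theorems of Besicovitch and Marstrand}
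\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E\subset\R^n$ have finite $\cH^m$ measure and positive lower density. Assume that, around almost every point, $E$ fails to be flat at a positive proportion of scales. We prove two theorems.

\noindent
The first is about radial projections. If $m=n-1$, the points from which $E$ is visible lie in countably many affine planes of dimension $n-2$.

\noindent
The second is about orthogonal projections. For every $m$, the exceptional set in the Besicovitch--Federer theorem is covered by countably many Lipschitz hypersurfaces of the Grassmannian.

\noindent
In the plane, both exceptional sets are therefore countable. Both theorems are sharp.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is radial projection in $\R^n$ at the critical dimension $n-1$.

Fix integers $1\le m<n$. We write $G(m,n)$ for the space of $m$-dimensional subspaces of $\R^n$, and $\pi_V$ for the orthogonal projection onto $V\in G(m,n)$. The radial projection from $x\in\R^n$ is $\pi_x(z)=(z-x)/|z-x|$. For a Borel set $E\subset\R^n$, put
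\begin{align*}
\Vis(E)&:=\{x\in\R^n\mid \cH^{n-1}(\pi_x(E\setminus\{x\}))>0\},\\
\Exc(E)&:=\{V\in G(m,n)\mid \cH^m(\pi_V(E))>0\}.
\end{align*}
We say that $E$ is \emph{visible} from the points of $\Vis(E)$.

Here is the background. A set with $\dim E<n-1$ is visible from no point, and one asks for the dimension of $\pi_x(E)$. Bright and Gan \cite{BG} proved that if $\dim E\in(k-1,k]$ with $k\le n-1$, then $\pi_x$ preserves the dimension of $E$ outside a set of points $x$ of dimension at most $k$. See \cite{OSW,Ren,CS} for later work. A set with $\dim E>n-1$ is visible from almost every point, and Orponen \cite{Or} found the sharp bound for the exceptions. When $0<\cH^{n-1}(E)<\infty$, the answer depends on rectifiability. There are two classical theorems for a purely $m$-unrectifiable set $E$ with $\cH^m(E)<\infty$.
\begin{enumerate}[label=(\roman*)]
\item (Besicovitch--Federer, see \cite[Chapter 18]{Mat}) $\Exc(E)$ has measure zero.
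\item (Marstrand \cite{Mar}, Mattila \cite{Mat81}) If $m=n-1$, then $\dim\Vis(E)\le n-1$.
\end{enumerate}
In the plane, both exceptional sets can have dimension one; see \cite{Mar} and Section \ref{sec4}. The set constructed in Section \ref{sec4} is nearly flat at most scales. We show that, among sets of positive lower density, such flatness is the only source of large exceptional sets.

For a Radon measure $\nu$ on $\R^n$, let $\nu_{z,r}(A):=r^{-m}\nu(z+rA)$. A measure is \emph{flat} if it equals $c\cH^m|_V$ for some $c\ge0$ and $V\in G(m,n)$. As in \cite{Tol}, the distance to flatness is
\[
\alpha(\nu):=\inf_{\sigma\text{ flat}}\ \sup\Big\{\Big|\int\varphi\,d(\nu-\sigma)\Big| : \operatorname{Lip}\varphi\le1,\ \spt\varphi\subset B(0,1)\Big\}.
\]

\begin{definition}\label{def}
Let $E\subset\R^n$ be a Borel set with $\cH^m(E)<\infty$, and let $\mu=\cH^m|_E$. We call $E$ a \emph{mean non-flat $m$-set} if, for $\mu$-almost every $z$,
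\begin{gather}
\liminf_{r\to0}r^{-m}\mu(B(z,r))>0,\label{lower}\\
\limsup_{T\to\infty}\frac1T\int_0^T\alpha(\mu_{z,e^{-u}})\,du>0.\label{mean}
\end{gather}
\end{definition}

Under \eqref{lower}, the Marstrand--Mattila criterion \cite[Theorem 16.7]{Mat} says that $E$ is purely unrectifiable if and only if $\limsup_{r\to0}\alpha(\mu_{z,r})>0$ almost everywhere. So \eqref{mean} is pure unrectifiability with an average over the scales. In particular, it implies that $\mu$ vanishes on every affine $m$-plane.

The definition covers every compact Ahlfors $m$-regular set for which there is $\beta>0$ such that no small piece $E\cap B(z,r)$, $z\in E$, lies within $\beta r$ of an $m$-plane. This includes all $m$-dimensional self-similar sets with the open set condition that are not contained in an $m$-plane, and their diffeomorphic images. No self-similarity is assumed in our theorems.

\begin{theorem}\label{radial}
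Let $E\subset\R^n$ be a mean non-flat $(n-1)$-set. Then $\Vis(E)$ is covered by countably many affine planes of dimension $n-2$. In particular, $\Vis(E)$ is countable when $n=2$.
\end{theorem}

\begin{theorem}\label{orth}
Let $E\subset\R^n$ be a mean non-flat $m$-set. Then $\Exc(E)$ is covered by countably many Lipschitz hypersurfaces of $G(m,n)$. In particular,
\[
\dim\Exc(E)\le m(n-m)-1,
\]
and $\Exc(E)$ is countable when $n=2$.
\end{theorem}

Neither conclusion can be improved. \emph{Every} countable union of affine $(n-2)$-planes is contained in $\Vis(E)$ for some compact mean non-flat set $E$, and $\Exc(E)$ can contain a smooth hypersurface.

The same rigidity holds for all $C^1$ maps at once.

\begin{theorem}\label{maps}
Let $E\subset\R^n$ be a mean non-flat $m$-set. There are sets $\Sigma(z)\subset G(m,n)$, $z\in E$, each covered by countably many Lipschitz hypersurfaces, such that every $C^1$ map $f:\R^n\to\R^m$ satisfies
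\[
\cH^m\big(f(\{z\in E\mid(\ker Df(z))^\perp\notin\Sigma(z)\})\big)=0.
\]
\end{theorem}

\begin{corollary}\label{cor}
\begin{enumerate}[label=(\alph*)]
\item Let $A,B\subset\R$ be compact Ahlfors regular sets of dimensions $s$ and $1-s$, where $0<s<1$. Then $A+tB$ has positive length for at most countably many $t\in\R$.
\item Let $E\subset\R^2$ be a mean non-flat $1$-set. Then $\{|z-x|:z\in E\}$ has positive length for at most countably many $x\in\R^2$.
\item Let $N\ge3$, and let $r_1,\dots,r_N>0$ have sum $1$. Up to affine changes of coordinate, at most countably many systems $\{x\mapsto r_ix+b_i\}_{i=1}^N$ on $\R$ have an attractor of positive length.
\end{enumerate}
\end{corollary}

The closest earlier results concern self-similar sets. Kenyon \cite{Ken} and Lagarias and Wang \cite{LW} related projections of positive length to tilings of the line. For the one-dimensional Sierpi\'nski gasket this identifies $\Exc(E)$ as a dense set of rational directions. Ero\u{g}lu \cite{Ero} treated dense rotations. Simon and Solomyak \cite{SS} proved that purely unrectifiable planar self-similar $1$-sets with the open set condition are visible from no point, and Bond, {\L}aba and Zahl \cite{BLZ} gave a quantitative version. D\k{a}browski \cite{Dab} proved a quantitative form of (i) for Ahlfors regular sets in the plane. To our knowledge, no smaller bound for the dimension of either exceptional set was known for general regular sets that are non-flat at every scale.

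The proofs have two steps. Proposition \ref{tiling} shows that an image of positive measure forces typical blow-ups of $E$ to project injectively onto an \emph{exactly} uniform measure. Proposition \ref{rigid} differentiates this identity with respect to the direction of projection. The idea of blowing up a set of positive measure to get a tiling comes from \cite{Ken,LW}. In place of self-similarity we use the tangent measure distributions of Bandt and Graf, and their Palm property, which is due to M\"orters and Preiss \cite{MP}. Blow-ups were used in other projection problems by O'Neil \cite{ON} and by Hochman and Shmerkin \cite{HS}. We do not know whether \eqref{lower} can be dropped.

Section \ref{sec2} contains the two propositions and the proof of Theorem \ref{radial}. Theorems \ref{orth} and \ref{maps} and Corollary \ref{cor} are proved in Section \ref{sec3}. The examples are in Section \ref{sec4}.

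\subsection{Notation}
Balls are open, and $f_\#\nu$ is the image of $\nu$ under $f$. A \emph{Lipschitz hypersurface} of a $d$-dimensional manifold is a set which, in a smooth chart, lies in the graph of a Lipschitz function of $d-1$ variables. For $d=1$ it is a point.

Two elementary lemmas will be needed.

\begin{lemma}\label{classes}
Let $Q$ be a finite Borel measure on a separable metric space, and let $k\ge1$. Let $\{\Omega_x\}_{x\in X}$ be any family of Borel sets of positive measure. Then $X$ is a countable union of classes $S$ with the following property: there is $c_S>0$ such that
\[
Q(\Omega_{x_1}\cap\dots\cap\Omega_{x_k})\ge c_S\qquad\text{for all }x_1,\dots,x_k\in S.
\]
\end{lemma}

\begin{proof}
Since $L^1(Q)$ is separable, there is a countable family of Borel sets which approximates every Borel set in measure. For each $x$, it contains a set $C$ with $Q(C)>0$ and $Q(C\setminus\Omega_x)\le Q(C)/(2k)$. Classify $x$ according to $C$, and take $c_S=Q(C)/2$.
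\end{proof}

A \emph{tangent direction} of $S\subset\R^d$ at $x\in S$ is a limit of vectors $(x_j-x)/|x_j-x|$, where $x_j\in S\setminus\{x\}$ and $x_j\to x$.

\begin{lemma}\label{cone}
Suppose that at each $x\in S$ the tangent directions of $S\subset\R^d$ span a proper subspace. Then $S$ is covered by countably many Lipschitz hypersurfaces.
\end{lemma}

\begin{proof}
Fix a countable dense set of unit vectors. For each $x\in S$ there are a vector $e$ in this set and an integer $k$ such that $|(x'-x)\cdot e|\le|x'-x|/2$ for all $x'\in S\cap B(x,1/k)$. A set of diameter less than $1/k$ whose points share the same $e$ and $k$ is a Lipschitz graph over a subset of $e^\perp$.
\end{proof}

\subsection{Blow-ups and tilings}
Let $\cM$ be the space of Radon measures on $\R^n$ with the vague topology. It is a Polish space, and $\alpha$ is continuous on it. Scalings and translations act by
\[
S_u\nu:=\nu_{0,e^{-u}},\qquad T_x\nu:=\nu_{x,1}.
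\]
Let $\cR$ be the set of $\nu\in\cM$ such that $0\in\spt\nu$ and, for some $A\ge1$,
\[
A^{-1}r^m\le\nu(B(x,r))\le Ar^m\qquad\text{for all }x\in\spt\nu,\ r>0.
\]
For $V\in G(m,n)$, we write points of $\R^n$ as $x=(a,y)\in V\times V^\perp$. Let $\cB_V$ be the set of $\nu\in\cR$ such that $(\pi_V)_\#\nu$ has a bounded density.

\begin{definition}\label{deftile}
A measure $\nu\in\cR$ \emph{tiles} $V$, written $\nu\in\cT_V$, if
\begin{enumerate}[label=(T\arabic*)]
\item $(\pi_V)_\#\nu=c\cH^m|_V$ for some $0<c<\infty$;
\item for $\nu$-almost every $x$, we have $\spt\nu\cap(x+V^\perp)=\{x\}$.
\end{enumerate}
\end{definition}

Define the \emph{height}
\[
h(\nu,V,R):=\sup\{|x|:x\in\spt\nu,\ |\pi_V(x)|<R\}.
\]
Then
\begin{equation}\label{height}
h(\nu,V,R)<\infty\qquad\text{for all }\nu\in\cB_V,\ R>0.
\end{equation}
Otherwise the set $\{|\pi_V(x)|<R+1\}$ would contain infinitely many disjoint unit balls centered on $\spt\nu$, and would have infinite measure. This is where lower regularity is essential.

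Let $\cD_R$ be the set of smooth functions on $V$ with compact support in $B(0,R)$ and with integral zero. For $\nu\in\cT_V$, define
\[
\cN_R(\nu,V):=\Big\{\tau\in\Hom(V^\perp,V):\int\nabla\varphi(a)\cdot\tau y\,d\nu(a,y)=0\text{ for all }\varphi\in\cD_R\Big\}.
\]
The integrals exist by \eqref{height}. These finite-dimensional spaces decrease with $R$, so they are eventually constant. We denote the final space by $\cN(\nu,V)$, and the least positive integer $R$ at which it is attained by $R(\nu,V)$.

The sets and functions just defined are Borel, jointly in $(\nu,V)$. Indeed, $h$ is lower semicontinuous, and countably many test functions suffice in (T1) and in the definitions of $\cB_V$ and $\cN_R$. For (T2), note that $\spt\nu$ meets a compact set if and only if $\nu$ charges its $1/k$-neighborhood for every $k$.

\section{The exceptional set for radial projections}\label{sec2}

The goal of this section is Theorem \ref{radial}. We deduce it from two propositions, which are stated for all $m$ because Section \ref{sec3} uses them too. Throughout, $\mu=\cH^m|_E$, and $\Tan(z)$ is the set of limits of $\mu_{z,r}$ along sequences $r\to0$.

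\begin{proposition}\label{tiling}
Let $E$ be a mean non-flat $m$-set. There are a Borel set $E_0\subset E$ of full measure and a Borel family $\{P_z\}_{z\in E_0}$ of probability measures on $\cM$ with the following properties.
\begin{enumerate}
\item $P_z$ is carried by $\Tan(z)\subset\cR$, and it gives positive mass to the non-flat measures.
\item Let $\Sigma(z):=\{V:P_z(\cT_V)=1\}$ for $z\in E_0$, and $\Sigma(z):=\emptyset$ otherwise. If $O\subset\R^n$ is open and $f:O\to\R^m$ is $C^1$, then
\[
\cH^m\big(f(\{z\in E\cap O\mid(\ker Df(z))^\perp\notin\Sigma(z)\})\big)=0.
\]
\end{enumerate}
\end{proposition}

Near a given $V$, we parametrize $G(m,n)$ as follows. For $\tau\in\Hom(V^\perp,V)$, let
\[
L_\tau(a,y):=a+\tau y,\qquad V_\tau:=(\ker L_\tau)^\perp.
\]
The map $\tau\mapsto V_\tau$ is a smooth parametrization of a neighborhood of $V=V_0$.

\begin{proposition}\label{rigid}
Let $\nu\in\cT_V$ be non-flat. Then $\cN(\nu,V)$ is a proper subspace of $\Hom(V^\perp,V)$. Moreover, let $R\ge R(\nu,V)$, and let $\tau_j\to0$ satisfy
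\[
\nu\in\cT_{V_{\tau_j}}\text{ for all }j,\qquad\sup_jh(\nu,V_{\tau_j},R)<\infty.
\]
\begin{enumerate}
\item If $\tau_j\ne0$ and $\tau_j/|\tau_j|\to\tau$, then $\tau\in\cN(\nu,V)$.
\item If $m=n-1$, then $V_{\tau_j}^\perp\subset Y$ for all large $j$. Here $Y$ is a proper subspace of $\R^n$ which contains $V^\perp$ and depends only on $\nu$ and $V$.
\end{enumerate}
\end{proposition}

We begin with the deduction of the theorem.

\begin{proof}[Proof that Propositions \ref{tiling} and \ref{rigid} imply Theorem \ref{radial}]
Here $m=n-1$. Let $Q=\int\delta_z\times P_z\,d\mu(z)$, a finite measure on $E_0\times\cM$. For $z\ne x$, put $V(z,x)=(z-x)^\perp$. This is the orthogonal complement of $\ker D\pi_x(z)$.

Let $x\in\Vis(E)$. Apply Proposition \ref{tiling}(2) to $\pi_x$, using finitely many charts of the sphere. It shows that the set
\[
\{z\in E_0\setminus\{x\}\mid V(z,x)\in\Sigma(z)\}
\]
has an image of positive measure under $\pi_x$. Since $\pi_x$ is locally Lipschitz, this set has positive $\mu$-measure. By Proposition \ref{tiling}(1) and \eqref{height}, there are integers $R$ and $H$ such that
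\begin{align*}
\Omega_x:=\{(z,\nu)\mid\ &z\ne x,\ \nu\in\cT_{V(z,x)}\text{ is non-flat},\\
&R(\nu,V(z,x))\le R,\ h(\nu,V(z,x),R)\le H\}
\end{align*}
has positive $Q$-measure. We split $\Vis(E)$ according to $(R,H)$, and then split each part by Lemma \ref{classes} with $k=n$. Let $S$ be one of the resulting countably many classes. We claim:
\begin{equation}\label{local}
\text{each $x\in S$ has a neighborhood in which $S$ lies in an affine $(n-2)$-plane.}
\end{equation}
Countably many such neighborhoods cover $S$, so \eqref{local} proves the theorem.

Suppose \eqref{local} fails at $x$. Then for every $j$ there are $x_j^1,\dots,x_j^{n-1}\in S\cap B(x,1/j)$ which together with $x$ span an affine hyperplane $\Pi_j$. The sets
\[
A_j=\Omega_x\cap\Omega_{x_j^1}\cap\dots\cap\Omega_{x_j^{n-1}}
\]
satisfy $Q(A_j)\ge c_S$, so $Q(\limsup_jA_j)\ge c_S$. Also $\mu(\bigcup_j\Pi_j)=0$. Hence there is a pair $(z,\nu)$ which belongs to infinitely many $A_j$ and satisfies
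\begin{equation}\label{off}
z\notin\bigcup_j\Pi_j.
\end{equation}
We keep only the indices $j$ with $(z,\nu)\in A_j$.

For each $i$, the planes $V(z,x_j^i)$ converge to $V(z,x)$. They are tiled by $\nu$, and their heights at radius $R$ are at most $H$. Let $Y$ be the subspace given by Proposition \ref{rigid}(2) for $\nu$ and $V(z,x)$. It contains $x-z$, and for large $j$ it contains $x_j^i-z$ for all $i$. Thus $\Pi_j\subset z+Y$. Since $\dim Y\le n-1$, we get $\Pi_j=z+Y$, which contradicts \eqref{off}.
\end{proof}

\subsection{Proof of Proposition \ref{tiling}}
For a probability measure $P$ on $\cM$, we say that $P$ is \emph{stationary} if it is invariant under every $S_u$. We say that $P$ is \emph{Palm} if
\begin{equation}\label{palm}
\iint G(\nu,x)\,d\nu(x)\,dP(\nu)=\iint G(T_x\nu,-x)\,d\nu(x)\,dP(\nu)
\end{equation}
for all Borel functions $G\ge0$. Suppose that $P$ is Palm and carried by $\cR$. Taking $G(\nu,x)=1_N(\nu)$ for a Borel set $N\subset\cM$, we see that
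\begin{equation}\label{typical}
P(N)=0\iff\text{for $P$-a.e.\ $\nu$ and $\nu$-a.e.\ $x$, we have }T_x\nu\notin N.
\end{equation}
In words, the origin behaves like a typical point of $\nu$.

Consider the averages
\[
P_{z,T}:=\frac1T\int_0^T\delta_{\mu_{z,e^{-u}}}\,du.
\]
The next lemma is known; see \cite[Lemma 14.7]{Mat} and \cite{MP}. The proof is short in our setting, so we include it.

\begin{lemma}\label{MP}
For $\mu$-almost every $z$, the family $\{\mu_{z,r}\}_{0<r\le1}$ is relatively compact and $\Tan(z)\subset\cR$. Moreover, every weak limit point of $P_{z,T}$ as $T\to\infty$ is stationary, Palm, and carried by $\Tan(z)$.
\end{lemma}

\begin{proof}
The upper density of $\mu$ is finite almost everywhere, because $\cH^m(E)<\infty$. By \eqref{lower}, almost every point therefore belongs, for some integer $A$, to
\[
F=\{z: \mu(B(z,r))\le Ar^m\text{ for }r>0,\ \ \mu(B(z,r))\ge A^{-1}r^m\text{ for }0<r\le1\}.
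\]
Fix $A$. Almost every $z\in F$ satisfies
\begin{equation}\label{density}
\mu(B(z,r)\setminus F)=o(r^m)\qquad\text{as }r\to0.
\end{equation}
For such $z$, the upper bound in the definition of $F$ gives relative compactness. If $\nu=\lim\mu_{z,r_i}\in\Tan(z)$, then $0\in\spt\nu$. By \eqref{density}, each point of $\spt\nu$ is a limit of points of $(F-z)/r_i$. So $\nu$ inherits both bounds, and $\nu\in\cR$. Limit points of $P_{z,T}$ are carried by the compact set $\Tan(z)$. They are stationary because $S_u\mu_{z,r}=\mu_{z,e^{-u}r}$.

It suffices to verify \eqref{palm} for a suitable countable family of functions
\[
G(\nu,x)=\Phi\Big(\int\varphi_1\,d\nu,\dots,\int\varphi_l\,d\nu\Big)\psi(x),
\]
where $\Phi$ is bounded and Lipschitz, and $\varphi_i,\psi$ are Lipschitz with compact support. Fix such a $G$. Constants below may depend on $G$, $A$ and $\mu(\R^n)$. Define
\begin{gather*}
K_r(z,z')=r^{-m}\Big[G\Big(\mu_{z,r},\frac{z'-z}r\Big)-G\Big(\mu_{z',r},\frac{z-z'}r\Big)\Big],\\
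D_r(z)=\int_FK_r(z,z')\,d\mu(z').
\end{gather*}
The kernel $K_r$ is antisymmetric, is $O(r^{-m})$, and vanishes unless $|z-z'|\lesssim r$. As a function of $z\in F$, it is Lipschitz with constant $O(r^{-m-1})$. Hence, on $F$, the function $D_r$ is $O(1)$ and has Lipschitz constant $O(1/r)$. For $s\le r$, antisymmetry gives
\[
\Big|\int_FD_sD_r\,d\mu\Big|=\frac12\Big|\int_F\int_FK_s(z,z')\big(D_r(z)-D_r(z')\big)\,d\mu(z')\,d\mu(z)\Big|\lesssim\frac sr.
\]
It follows that
\[
\int_F\Big|\frac1T\int_0^TD_{e^{-u}}(z)\,du\Big|^2d\mu(z)\lesssim\frac1T.
\]
Summing over $T=j^2$, we see that the inner averages tend to zero along this sequence for almost every $z\in F$. As $D_r$ is bounded, they tend to zero as $T\to\infty$.

Finally, the function
\[
\Psi(\nu)=\int\big[G(\nu,x)-G(T_x\nu,-x)\big]\,d\nu(x)
\]
is continuous on $\cM$. By \eqref{density}, $\Psi(\mu_{z,r})=\int K_r(z,z')\,d\mu(z')=D_r(z)+o(1)$. Thus $\int\Psi\,dP=0$ for every limit point $P$ of $P_{z,T}$.
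\end{proof}

The following lemma is the main point: under a stationary Palm distribution, a bounded projection is automatically a tiling.

\begin{lemma}\label{exact}
Let $P$ be a stationary Palm distribution carried by $\cR$, and let $V\in G(m,n)$. Then $P(\cB_V\setminus\cT_V)=0$.
\end{lemma}

\begin{proof}
Note that $\cB_V$ is invariant under $S_u$. Also, for $\nu\in\cR$ and $x\in\spt\nu$, we have $T_x\nu\in\cB_V$ if and only if $\nu\in\cB_V$.

We first prove (T1). For $\nu\in\cB_V$, let $\rho_\nu$ be the density of $(\pi_V)_\#\nu$, and let
\[
\omega(\nu)=\sup\Big\{\Big|\int_V\varphi\rho_\nu\Big|:\varphi\in\cD_1,\ |\varphi|\le1\Big\}.
\]
The density associated with $S_uT_x\nu$ is $a\mapsto\rho_\nu(\pi_V(x)+e^{-u}a)$. Hence $\omega(S_uT_x\nu)\to0$ as $u\to\infty$ whenever $\pi_V(x)$ is a Lebesgue point of $\rho_\nu$. This holds for $\nu$-almost every $x$, because $(\pi_V)_\#\nu$ is absolutely continuous. By \eqref{typical}, for $P$-almost every $\nu\in\cB_V$ we have $\omega(S_k\nu)\to0$ as the integer $k$ tends to infinity. Stationarity and dominated convergence give
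\[
\int_{\cB_V}\min\{\omega(\nu),1\}\,dP(\nu)=\lim_{k\to\infty}\int_{\cB_V}\min\{\omega(S_k\nu),1\}\,dP(\nu)=0.
\]
Using stationarity again, almost every $\nu\in\cB_V$ satisfies $\omega(S_{-k}\nu)=0$ for all $k$. Then $\rho_\nu$ is constant on each ball $B(0,e^k)$. Since $\nu\ne0$, this is (T1).

Next we prove (T2). Let
\[
N=\{\nu\in\cB_V\mid\spt\nu\cap V^\perp\ne\{0\}\}.
\]
If $x\in\spt\nu\cap V^\perp$, then $h(S_k\nu,V,1)\ge e^k|x|$. So $h(S_k\nu,V,1)\to\infty$ for $\nu\in N$. For every $H$, Fatou's lemma and stationarity give
\[
P(N)\le\liminf_{k\to\infty}P\{\nu\in\cB_V:h(S_k\nu,V,1)>H\}=P\{\nu\in\cB_V:h(\nu,V,1)>H\}.
\]
The right side tends to zero as $H\to\infty$, by \eqref{height}. Thus $P(N)=0$. By \eqref{typical}, for almost every $\nu\in\cB_V$ and $\nu$-almost every $x$, we have $T_x\nu\in\cB_V\setminus N$. This is (T2).
\end{proof}

\begin{proof}[Proof of Proposition \ref{tiling}]
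Let $E_0$ be a Borel set of full measure on which \eqref{mean} and the conclusions of Lemma \ref{MP} hold. Choose bounded continuous functions $g_1,g_2,\dots$ on $\cM$ which separate probability measures, with $g_1=\min\{\alpha,1\}$. For $z\in E_0$, the limit points of the sequence $(P_{z,k})_{k\ge1}$ form a non-empty compact set, which depends on $z$ in a Borel way. Let $P_z$ be the limit point for which $(\int g_i\,dP_z)_{i\ge1}$ is lexicographically largest. This is a Borel selection. Since $\alpha(\mu_{z,r})$ is bounded for $r\le1$, \eqref{mean} gives $\int g_1\,dP_z>0$. This proves (1).

For (2), let $\lambda=f_\#(\mu|_O)$, a finite measure on $\R^m$. By the Lebesgue differentiation theorem, for almost every $b\in\R^m$ there is $c_b\in[0,\infty)$ such that $\lambda_{b,r}\to c_b\cH^m$ vaguely as $r\to0$. The set $f(O\cap E\setminus E_0)$ is null, since $f$ is locally Lipschitz. It is therefore enough to take $z\in E_0\cap O$ such that $b=f(z)$ is one of these points, and to show that $V=(\ker Df(z))^\perp$ lies in $\Sigma(z)$.

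Let $0\le\varphi\in C_c(\R^m)$, and let $\psi\in C_c(\R^n)$ with $0\le\psi\le1$. For small $r$,
\[
\int\psi(x)\,\varphi\Big(\frac{f(z+rx)-b}r\Big)\,d\mu_{z,r}(x)\le\int\varphi\,d\lambda_{b,r}.
\]
Given $\nu\in\Tan(z)$, let $r\to0$ along a sequence that defines $\nu$, and then let $\psi\uparrow1$. We obtain
\[
Df(z)_\#\nu\le c_b\cH^m.
\]
As $\nu\ne0$, the map $Df(z)$ has rank $m$, and $\nu\in\cB_V$. Thus $P_z(\cB_V)=1$, and Lemma \ref{exact} gives $P_z(\cT_V)=1$.
\end{proof}

\subsection{Proof of Proposition \ref{rigid}}
By (T2), the conditional measures of $\nu$ on the fibers of $\pi_V$ are point masses. Together with (T1), this gives a Borel function $g:V\to V^\perp$ and a constant $c>0$ such that
\[
\int\psi\,d\nu=c\int_V\psi(a,g(a))\,da\qquad\text{for all Borel }\psi\ge0.
\]
By \eqref{height}, $g$ is locally essentially bounded. Thus $\tau\in\cN_R(\nu,V)$ if and only if the distribution $\operatorname{div}(\tau g)$ is constant on $B(0,R)$, and
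\begin{equation}\label{div}
\cN(\nu,V)=\{\tau\mid\operatorname{div}(\tau g)\text{ is constant on }V\}.
\end{equation}
If this space contained every $\tau$, then every first derivative of every component of $g$ would be constant. Then $g$ would be affine, and since $0\in\spt\nu$, the measure $\nu$ would be flat. So $\cN(\nu,V)$ is a proper subspace.

\begin{proof}[Proof of (1)]
We have $L_\tau=L_\tau\circ\pi_{V_\tau}$, and $L_\tau$ maps $V_\tau$ bijectively onto $V$. Since $\nu$ tiles $V_{\tau_j}$, the measure $(L_{\tau_j})_\#\nu$ is a constant multiple of Lebesgue measure on $V$. Therefore
\begin{equation}\label{zero}
\int\varphi(a+\tau_jy)\,d\nu(a,y)=0\qquad\text{for all }\varphi\in\cD_R.
\end{equation}
Moreover, $L_\tau L_\tau^*=I+\tau\tau^*\ge I$, so $|\pi_{V_\tau}(x)|\le|L_\tau x|$. By the bound on the heights, the integrand in \eqref{zero} vanishes on $\spt\nu$ outside a ball that does not depend on $j$. Both statements also hold with $0$ in place of $\tau_j$. We may therefore use dominated convergence:
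\[
0=\lim_{j\to\infty}\int\frac{\varphi(a+\tau_jy)-\varphi(a)}{|\tau_j|}\,d\nu=\int\nabla\varphi(a)\cdot\tau y\,d\nu.
\]
So $\tau\in\cN_R(\nu,V)=\cN(\nu,V)$.
\end{proof}

\begin{proof}[Proof of (2)]
Identify $V^\perp$ with $\R$ and $\Hom(V^\perp,V)$ with $V$. Then $U=\cN(\nu,V)$ is a proper subspace of $V$. Put $Y=U\oplus V^\perp$. Since $V_{\tau_j}^\perp$ is spanned by $(-\tau_j,1)$, we need to show that $\tau_j\in U$ for large $j$.

Write $a=a'+a''$ with $a'\in U$ and $a''\perp U$. By \eqref{div}, the derivatives of $g$ along $U$ are constant. So there are $p\in U$ and a locally bounded function $g_0$ such that
\[
g(a)=p\cdot a'+g_0(a'')\qquad\text{for almost every }a.
\]
Let $v\in U$ satisfy $|v|\le1$ and $|p||v|\le1/2$. For fixed $a''$, the map
\[
a'\mapsto a'+\big(p\cdot a'+g_0(a'')\big)v
\]
is an affine bijection of $U$, and its Jacobian $1+p\cdot v$ does not depend on $a''$. By Fubini's theorem,
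\begin{equation}\label{zero2}
\int\varphi(a+vy)\,d\nu(a,y)=0\qquad\text{for all }\varphi\in\cD_R.
\end{equation}
If $|a+vg(a)|<R$, then $|a''|<R$ and $|a'|/2\le R+|g_0(a'')|$. So the integrand in \eqref{zero2} vanishes $\nu$-almost everywhere outside a ball that does not depend on $v$.

Now write $\tau_j=v_j+\sigma_j$ with $v_j\in U$ and $\sigma_j\perp U$. Suppose that $\sigma_j\ne0$ for infinitely many $j$. Along a subsequence, $\sigma_j/|\sigma_j|$ converges to a unit vector $\sigma\perp U$. By \eqref{zero}, \eqref{zero2} and dominated convergence, every $\varphi\in\cD_R$ satisfies
\[
0=\lim_{j\to\infty}\int\frac{\varphi(a+\tau_jy)-\varphi(a+v_jy)}{|\sigma_j|}\,d\nu=\int\nabla\varphi(a)\cdot\sigma y\,d\nu.
\]
Hence $\sigma\in\cN_R(\nu,V)=U$, a contradiction.
\end{proof}

\section{The exceptional set in the Besicovitch--Federer theorem}\label{sec3}

Theorems \ref{orth} and \ref{maps} both follow from the next proposition.

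\begin{proposition}\label{hyper}
Let $Q$ be a finite Borel measure on $\cR$. Then the set
\[
X=\big\{V\in G(m,n)\mid Q\{\nu\in\cT_V:\nu\text{ is non-flat}\}>0\big\}
\]
is covered by countably many Lipschitz hypersurfaces. If $m=1$ and $Q$-almost no $\nu$ is supported in a hyperplane, then $X$ is countable.
\end{proposition}

\begin{proof}[Proof that Proposition \ref{hyper} implies Theorems \ref{orth} and \ref{maps}]
Let $P_z$ and $\Sigma(z)$ be as in Proposition \ref{tiling}. For $Q=P_z$, part (1) of that proposition gives $\Sigma(z)\subset X$. Together with part (2), this proves Theorem \ref{maps}.

For Theorem \ref{orth}, take $Q=\int P_z\,d\mu(z)$. Let $V\in\Exc(E)$. By Proposition \ref{tiling}(2) with $f=\pi_V$, the set $\{z\in E_0:V\in\Sigma(z)\}$ has a projection of positive measure. So it has positive $\mu$-measure, and part (1) gives $V\in X$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{hyper}]
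Let $d=m(n-m)$. For each $V\in X$, there are integers $R$ and $H$ such that
\[
\Omega_V=\{\nu\in\cT_V\mid\nu\text{ is non-flat},\ R(\nu,V)\le R,\ h(\nu,V,R)\le H\}
\]
has positive measure. Split $X$ according to $(R,H)$, and then by Lemma \ref{classes} with $k=d+1$. Let $S$ be a class, and let $V\in S$. By Lemma \ref{cone}, it suffices to show that the tangent directions of $S$ at $V$ span a proper subspace. This property does not depend on the chart, so we use the coordinate $\tau$.

If it fails, there are $d$ sequences $\tau_j^i\to0$ of nonzero elements such that $V_{\tau_j^i}\in S$ and $\tau_j^i/|\tau_j^i|\to\tau^i$, where $\tau^1,\dots,\tau^d$ is a basis of $\Hom(V^\perp,V)$. The sets
\[
\Omega_V\cap\bigcap_{i=1}^d\Omega_{V_{\tau_j^i}},\qquad j\ge1,
\]
have measure at least $c_S$. So a set of $\nu$ of positive measure lies in infinitely many of them. For such $\nu$, Proposition \ref{rigid}(1) puts every $\tau^i$ in the proper subspace $\cN(\nu,V)$. This is a contradiction.

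Now let $m=1$. By \eqref{div}, if $0\ne\tau\in\cN(\nu,V)$, then $\tau g$ is affine and $\nu$ is supported in a hyperplane. Under the additional assumption, we therefore have $\cN(\nu,V)=\{0\}$ for almost every $\nu\in\Omega_V$. The same argument with a single sequence shows that $S$ has no tangent direction at $V$. So every point of $S$ is isolated in $S$, and $S$ is countable.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
(a) The set $A\times B$ is Ahlfors $1$-regular. Every small ball centered on it contains four points of $A\times B$ that form a rectangle with sides comparable to the radius. So $A\times B$ is mean non-flat, and Theorem \ref{orth} applies.

(b) Repeat the proof of Theorem \ref{radial} with $f(z)=|z-x|$ and $V(z,x)=\operatorname{span}(z-x)$. When $n=2$, Proposition \ref{rigid}(2) says that $V(z,x_j^1)=V(z,x)$ for large $j$. This again gives $z\in\Pi_j$.

(c) Consider the maps $x\mapsto r_ix+(1-r_i)e_i$ on the simplex with vertices $e_1,\dots,e_N$, viewed as a subset of $\R^{N-1}$. Their images are disjoint, since $r_i+r_j<1$ for $i\ne j$. So their attractor $E$ is Ahlfors $1$-regular. Every small ball centered on $E$ contains a homothetic copy of $E$ of comparable size. Hence $E$ is mean non-flat, and none of its tangent measures is supported in a hyperplane. The proof of Theorem \ref{orth} and the last part of Proposition \ref{hyper} show that $\Exc(E)$ is countable.

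The attractor of $\{r_ix+b_i\}$ is the image of $E$ under the affine function that sends $e_i$ to $b_i/(1-r_i)$. Up to affine changes of coordinate on $\R$, non-constant affine functions correspond to elements of $G(1,N-1)$. This proves (c).
\end{proof}

\section{Sharpness}\label{sec4}

Let $K=C\times C$ be the four-corner Cantor set, where $C=\{\sum_{i\ge1}c_i4^{-i}:c_i\in\{0,3\}\}$. The function $(u,v)\mapsto2u+v$ maps $K$ onto $[0,3]$, and it maps each construction piece of $K$ onto an interval.

\subsection{The converse of Theorem \ref{radial}}
Let $K'\subset\R^2=\mathbb C$ be the image of a construction piece of $K$ under
\[
(u,v)\mapsto(1+u)e^{i(2u+v)}.
\]
This map is a diffeomorphism near $[0,1]^2$, and $K'$ meets every ray from the origin in an arc of directions. Let $J\subset\R^{n-2}$ be a closed cube. Then $K'\times J$ is a mean non-flat $(n-1)$-set. By Fubini's theorem, it is visible from every point of $\Pi=\{0\}\times\R^{n-2}$. We may take it as small as we like. Using similarities that preserve $\Pi$, we may place it inside any given ball.

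Now let $\Pi_1,\Pi_2,\dots$ be affine $(n-2)$-planes. Choose disjoint balls $B_j$ that converge to the origin. In $B_j$, choose such a set $E_j$ which is visible from all of $\Pi_j$ and satisfies $\cH^{n-1}(E_j)\le2^{-j}$. Then $E=\{0\}\cup\bigcup_jE_j$ is a compact mean non-flat set, and $\bigcup_j\Pi_j\subset\Vis(E)$.

\subsection{Sharpness of Theorem \ref{orth}}
Let $E=K\times[0,1]^{m-1}\subset\R^{m+1}\subset\R^n$. Consider the planes $V$ for which $V^\perp\cap\R^{m+1}$ is a line spanned by a vector $(1,-2,q)$ with $q\in\R^{m-1}$. They form a smooth hypersurface of $G(m,n)$. For such $V$, the restriction of $\pi_V$ to $\R^{m+1}$ has the same kernel as
\[
(u,v,w)\mapsto(2u+v,\ w-uq).
\]
By Fubini's theorem, this map sends $E$ to a set of positive measure. So $V\in\Exc(E)$.

\subsection{The average in \eqref{mean} is needed}
We give a purely unrectifiable Ahlfors $1$-regular set $E\subset\R^2$ with $\dim\Exc(E)=1$. Marstrand \cite{Mar} gave the first example with a one-dimensional exceptional set.

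Let $\epsilon_j(a)$ be the $j$-th binary digit of $a\in[0,1)$, let $n_k=k^3+k^2$, and put
\[
g(a)=\sum_{k\ge2}2^{-k^3}\epsilon_{n_k}(a).
\]
Let $\sigma$ be the image of Lebesgue measure under $a\mapsto(a,g(a))$, and let $E=\spt\sigma$.

Clearly $\sigma(B(z,r))\le2r$. Given $j$, let $k\ge2$ be minimal with $n_k>j$. If $a$ and $a'$ share their first $j$ digits and their $n_k$-th digit, then $|g(a)-g(a')|\lesssim2^{-j}$. Hence $\sigma$ is Ahlfors $1$-regular. Within distance $O(2^{-k^3})$ of any of its points, $E$ comes within $o(2^{-k^3})$ of all four vertices of a square of side $2^{-k^3}$. So $E$ is purely unrectifiable.

Suppose that $t\in[0,1]$ satisfies
\begin{equation}\label{digits}
\dist(2^{k^2-1}t,\mathbb Z)\le k^{-2}\qquad\text{for all }k\ge2.
\end{equation}
Let $\lambda_k$ be the image of Lebesgue measure on $[0,1)$ under
\[
f_k(a)=a+t\sum_{2\le i\le k}2^{-i^3}\epsilon_{n_i}(a).
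\]
On a dyadic interval $I$ of length $2^{-n_{k-1}}$, the map $f_{k-1}$ is a translation. The map $f_k$ moves the set $I\cap\{\epsilon_{n_k}=1\}$ by a further $t2^{-k^3}$. The set $\{\epsilon_{n_k}=1\}$ has period $2^{1-n_k}$, and by \eqref{digits} the shift is within $k^{-2}$ periods of a whole number of periods. So the symmetric difference between $I\cap\{\epsilon_{n_k}=1\}$ and its shift has measure
\[
\lesssim k^{-2}|I|+2^{-k^3}\lesssim k^{-2}|I|.
\]
Summing over $I$ gives $\|\lambda_k-\lambda_{k-1}\|\lesssim k^{-2}$ in total variation. The limit of $\lambda_k$ is therefore absolutely continuous. It is the image of $\sigma$ under $(a,y)\mapsto a+ty$, so this projection of $E$ has positive length.

Condition \eqref{digits} holds when the binary digits of $t$ vanish in the positions $k^2,\dots,k^2+\lceil2\log_2k\rceil$ for all $k\ge2$. These positions have density zero. Hence such $t$ form a set of Hausdorff dimension one.

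\end{document}
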